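# Sebő's 8/9 conjecture holds, with constant 7/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sebő's uniform cover conjecture states that, in every 3-edge-connected cubic graph, the all-8/9 vector dominates a convex combination of tours. It is the four-thirds conjecture for the traveling salesman problem restricted to 2/3-uniform points. The best previous constant was 17/18. We prove the conjecture with the smaller constant 7/8, for all 3-edge-connected graphs. The proof gives an algorithm that runs in expected polynomial time.

## 1. Introduction

A *tour* of a graph $G=(V,E)$ is a multiset of edges that is connected, spans $V$, and has even degree at every vertex. The four-thirds conjecture says that $\frac43x$ dominates a convex combination of tours for every point $x$ of the subtour elimination polytope. Equivalently, for each $k$, the all-$\frac{8}{3k}$ vector of every $k$-regular $k$-edge-connected graph dominates such a combination (Carr and Vempala; see [HNR]). Sebő [SBS] singled out the first nontrivial case.

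**Conjecture** ([SBS]; see also [BS, HNR, HN]). In every 3-edge-connected cubic graph, the all-$\frac89$ vector dominates a convex combination of tours.

To our knowledge, the previous record is 17/18.

| Constant | Source |
|---|---|
| $1$ | Wolsey's analysis of the Christofides–Serdyukov algorithm [W] |
| $18/19\approx0.947$ | Haddadan, Newman and Ravi [HNR] |
| $17/18\approx0.944$ | Haddadan and Newman [HN] |
| $8/9\approx0.889$ | conjectured |
| $\mathbf{7/8=0.875}$ | **this paper** |

The integrality gap bounds for general points [KKO] and half-integral points [GLL+] give constants only slightly below 1. The conjectured bound was known for Hamiltonian graphs [BS]. The corresponding bound on the length of a shortest tour was known for unit edge weights [BSSS, MS], where stronger results are available [WYY].

**Theorem 1.** Let $G=(V,E)$ be a 3-edge-connected graph, not necessarily cubic.

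1. There is a random tour of $G$ that uses each edge zero times, once and twice with probabilities $\frac5{16}$, $\frac12$ and $\frac3{16}$, respectively. In particular, the all-$\frac78$ vector is a convex combination of tours.
2. Given weights $c\in\mathbb Q_{\ge0}^E$, a tour of weight at most $\frac78c(E)$ can be found in expected polynomial time.

**Corollary 2.** The conjecture is true. Moreover, consider a weighted 3-edge-connected cubic graph for which the all-$\frac23$ vector is optimal for the subtour LP. A tour of weight at most $\frac{21}{16}=1.3125$ times the LP value can be found in expected polynomial time.

The corollary covers node-weighted TSP on 3-edge-connected cubic graphs, where $c(uv)=p(u)+p(v)$ for some $p\ge0$. Indeed, the LP value there is $2p(V)=\frac23c(E)$. The ratio obtained for that problem in [HNR] was $7/5$.

### Method and credit

Our method resembles the rounding scheme of Gupta, Lee, Li, Mucha, Newman and Sarkar [GLL+] for half-integral TSP, which builds on [HN]. It has three parts:

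- Decompose along minimum cuts, and connect each tight set using its own edges.
- In a piece without proper minimum cuts, *shift* the marginals at random, making some of them integral while preserving their mean.
- Round using the integrality of a matroid-based polytope.

In [GLL+] this scheme produces a tree, whose parity is corrected afterwards. Our proof has the opposite order. We use decomposition and shifting to sample an *even subgraph* $C$ with all marginals $\frac12$, and then use a matroid to connect it with doubled edges. The invariant that survives both decomposition and shifting is a lower bound on the expected cographic rank of $F\setminus C$, for all edge sets $F$ at once.

Several ingredients have earlier sources. Gluing over 3-edge cuts goes back to Cornuéjols, Naddef and Pulleyblank [CNP]. Boyd and Legault [BL] combined it with edge deletion to study 2-edge-connected subgraphs. Connecting cycles by a doubled tree, and counting removable edges, are standard in graphic TSP [BSSS, MS]. Wigal, Yoo and Yu [WYY] use an induction on even subgraphs through a prescribed edge in the unweighted setting.

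The proof below is self-contained, apart from the matroid greedy algorithm and the separating hyperplane theorem.

## 2. The surplus of a distribution

Graphs have no loops but may have parallel edges. A *cut* is a set $\delta(S)$ with $\emptyset\ne S\subsetneq V$. It is *proper* if both sides have at least two vertices, and it is a *3-cut* if it has three edges. We write $[P]$ for the indicator of a statement $P$.

Let $\mathcal G$ be the class of 3-edge-connected cubic graphs with at least four vertices. These graphs are simple. If $\delta(Y)$ is a proper 3-cut of $G\in\mathcal G$, then both sides have odd size. So the graph $G/Y$, obtained by contracting $Y$ to one vertex, is a smaller member of $\mathcal G$. Also, $G[Y]$ is connected, since at least three edges leave each of its components.

Call $G\in\mathcal G$ *prime* if it has no proper 3-cut. A prime graph other than $K_4$ has no triangle.

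An edge set $R$ of a connected graph $G$ is *removable* if $G-R$ is connected. The removable sets are the independent sets of the cographic matroid, whose rank function is

$$r_G(X)=|X|-\nu_G(X),\qquad \nu_G(X)=(\text{number of components of }G-X)-1.$$

An edge set is *even* if all its degrees are even. An even set meets every cut in an even number of edges.

Throughout, a *distribution on $G$* is the law of a random even set $C\subseteq E(G)$. An edge is *free* if it lies in $C$ with probability $\frac12$, and *forced* if it always lies in $C$. The *surplus* of $F\subseteq E(G)$ is

$$\sigma(F)=16\,\mathbb E\,r_G(F\setminus C)-5|F|.$$

The surplus under a mixture of distributions is the corresponding average of their surpluses.

**Definition.** A distribution is *good* if every edge is free or forced, and $\sigma(F)\ge5$ for every set $F$ of at least two free edges.

Our aim is a good distribution in which every edge is free. Section 6 turns it into tours.

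**Lemma 3.** Let $F$ be a set of free edges for a distribution on $G\in\mathcal G$. Then

$$\sigma(F)=3|F|-16\,\mathbb E\,\nu_G(F\setminus C).\tag{1}$$

Moreover:

- (a) If $F$ is a 3-cut, then $C\cap F$ is uniform over the four subsets of $F$ of even size.
- (b) If $F$ contains no cut, then $\sigma(F)=3|F|$. If $F$ contains exactly one cut and it is a 3-cut, then $\sigma(F)=3|F|-4$.
- (c) If $|F|\in\{2,3\}$, then $\sigma(F)\ge5$.

*Proof.* Equation (1) follows from $\mathbb E|F\setminus C|=|F|/2$.

In (a), $|C\cap F|$ is $0$ or $2$ and has mean $\frac32$, so $C\cap F=\emptyset$ with probability $\frac14$. For each $f\in F$, it follows that $C\cap F=F-f$ with probability $\frac12-\frac14=\frac14$.

In (b), $\nu_G(F\setminus C)$ is zero in the first case. In the second case it is the indicator that $C$ misses the 3-cut. Part (c) follows from (b) and 3-edge-connectivity. ∎

A *Hamilton triple* consists of three Hamilton cycles that together cover every edge exactly twice. The graph $K_4$ has one.

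**Lemma 4.** Suppose $G\in\mathcal G$ has a Hamilton triple $H_1,H_2,H_3$. The uniform distribution on $\{\emptyset,H_1,H_2,H_3\}$ is good, and every edge is free. Furthermore, $\sigma(F)\ge6$ whenever $|F|\ge2$ and $F$ is not a 3-cut.

*Proof.* Every edge lies in two of the four sets. Let $|F|\ge2$, and let $p$ be the number of components of $G-F$. Since $\nu_G(F\setminus H_i)=0$, equation (1) gives $\sigma(F)=3|F|-4(p-1)$.

If $p=1$, this is at least 6. If $p=2$, it equals 5 when $F$ is a 3-cut and is at least 8 otherwise. If $p\ge3$, then $|F|\ge3p/2$, so the integer $\sigma(F)$ is at least $4+p/2>5$. ∎

## 3. Two operations

### 3.1 Gluing

Let $D=\delta(Y)$ be a proper 3-cut of $G\in\mathcal G$. Put $G_1=G/Y$ and $G_2=G/(V\setminus Y)$. Their edge sets cover $E$ and intersect in $D$.

Take distributions on $G_1$ and $G_2$ in which the edges of $D$ are free, with surpluses $\sigma_1$ and $\sigma_2$. By Lemma 3(a), they induce the same uniform law on $D$. Sample $C_1$, then sample $C_2$ conditioned on $C_2\cap D=C_1\cap D$, and put $C=C_1\cup C_2$. Both $C_i$ have their original laws, and $C$ is even in $G$. We call the law of $C$ the *glued distribution*. It does not depend on which side is sampled first.

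**Lemma 5.** For $F\subseteq E$, write $F_i=F\cap E(G_i)$. The glued distribution satisfies

$$\sigma(F)\ge\sigma_1(F_1)+\sigma_2(F_2\cup D)-5,\tag{2}$$

$$\sigma(F)\ge\sigma_1(F_1\cup D)+\sigma_2(F_2)-5.\tag{3}$$

If both distributions are good, so is the glued distribution.

*Proof.* Let $X=F\setminus C$, and let $X_Y$ be the set of edges of $X$ with both ends in $Y$. The union of a removable set of $G/Y$ and a removable set of $G[Y]$ is removable in $G$. Hence

$$r_G(X)\ge r_{G_1}(F_1\setminus C_1)+r_{G[Y]}(X_Y).$$

We compare the last term with the rank in $G_2$ of the set

$$X'=(F_2\cup D)\setminus C_2=X_Y\cup(D\setminus C).$$

- Suppose $C\cap D=\emptyset$. Then $G_2-X'$ is $G[Y]-X_Y$ together with an isolated vertex. Thus $r_{G_2}(X')=r_{G[Y]}(X_Y)+2$.
- Suppose $|C\cap D|=2$. These two edges lie on a cycle of $C_2$, so their ends in $Y$ are connected in $G[Y]-X_Y$. The graphs $G_2-X'$ and $G[Y]-X_Y$ therefore have equally many components. Thus $r_{G_2}(X')=r_{G[Y]}(X_Y)+1$.

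The first case has probability $\frac14$, so $\mathbb E\,r_{G[Y]}(X_Y)=\mathbb E\,r_{G_2}(X')-\frac54$. Also $|F|=|F_1|+|F_2\cup D|-3$. Together these give (2), with constant $-20+15=-5$. Inequality (3) follows by symmetry.

Now suppose both distributions are good, and let $F$ be a set of at least two free edges. If $|F_1|\ge2$, then (2) gives $\sigma(F)\ge5$. If $|F_2|\ge2$, then (3) does. Otherwise $|F|=2$, and Lemma 3(c) applies. ∎

### 3.2 Deleting an edge

Let $G\ne K_4$ be prime, and let $f=uv$ be an edge. Form $G\ominus f$ by deleting $f$ and suppressing $u$ and $v$. That is, for $z\in\{u,v\}$, replace the remaining two-edge path through $z$ by a single edge $h_z$.

**Lemma 6.** We have $G\ominus f\in\mathcal G$, and $h_u,h_v$ have no common end. Every proper 3-cut of $G\ominus f$ has both ends of $h_u$ on one side and both ends of $h_v$ on the other.

*Proof.* Since $G$ is simple and triangle-free, the four ends of $h_u$ and $h_v$ are distinct. Consider a cut of $G\ominus f$ with $k$ edges.

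Suppose one side contains an end of $h_u$ and an end of $h_v$. Adding $u$ and $v$ to that side gives a cut of $G$ with $k$ edges. Hence $k\ge3$, and $k\ge4$ if the original cut is proper.

Otherwise, both ends of $h_u$ lie on one side and both ends of $h_v$ lie on the other. Add $u$ to the first side and $v$ to the second. This gives a proper cut of $G$ with $k+1$ edges, so $k\ge3$. ∎

An even set $C'$ of $G\ominus f$ *lifts* to an even set $C$ of $G$: replace each $h_z\in C'$ by its two-edge path. The lift never contains $f$.

Let $F\subseteq E(G)$. Its *projection* $F'\subseteq E(G\ominus f)$ consists of the unchanged edges in $F$, together with each $h_z$ whose path contains an edge of $F$. An end $z$ of $f$ is *full* if $\delta(z)-f\subseteq F$.

**Lemma 7.** Take a distribution on $G\ominus f$ with surplus $\sigma'$, and let $\sigma$ be the surplus of its lift. Let $F\subseteq E(G)$, and let $q$ be the number of full ends of $f$. Assume that $h_z$ is free for each full end $z$. Then

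$$\sigma(F)\ge\sigma'(F')-5q+\begin{cases}11&\text{if }f\in F,\\ 8\,[q\ge1]&\text{if }f\notin F.\end{cases}$$

*Proof.* We have $|F|=|F'|+q+[f\in F]$.

Fix $C'$, and put $X=F\setminus C$. Let $R'$ be a largest removable subset of $F'\setminus C'$ in $G\ominus f$. Replace each $h_z\in R'$ by one edge of its path that belongs to $F$. This gives $R\subseteq X$ such that $|R|=|R'|$ and $R+f$ is removable in $G$. So $r_G(X)\ge|R'|$ always, and $r_G(X)\ge|R'|+1$ if $f\in F$. This proves the lemma when $f\in F$ or $q=0$.

Suppose that $f\notin F$ and $z$ is a full end. With probability $\frac12$ we have $h_z\notin C'$. In that event, $f$ is the only edge at $z$ in $G-X$, so $\nu_G(X+f)=\nu_G(X)+1$. Hence

$$r_G(X)=r_G(X+f)\ge|R'|+1.$$

This adds $16\cdot\frac12=8$ to the bound. ∎

## 4. Choosing the edge to shift

**Lemma 8.** Every prime graph $G\ne K_4$ has an edge $e$ such that either $e$ lies on no 4-cycle or $G\ominus e$ has a Hamilton triple.

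*Proof.* Assume that every edge lies on a 4-cycle.

If $G$ contains $K_{2,3}$, then at most three edges leave its five vertices. By primality there is exactly one other vertex, so $G=K_{3,3}$. Then $G\ominus e=K_4$ for every $e$, and we are done. Assume from now on that $G$ contains no $K_{2,3}$.

A *ladder with $t$ rungs* is a subgraph consisting of disjoint paths $a_1\dots a_t$ and $b_1\dots b_t$ and the edges $a_ib_i$. Take a 4-cycle $abb'a'$. The third edge $aa''$ at $a$ lies on another 4-cycle, which by symmetry we may write as $abb''a''$. There is no triangle or $K_{2,3}$, so the six named vertices are distinct. They form a ladder with three rungs. Append rungs for as long as possible, obtaining a ladder $L$ with $t\ge3$ rungs.

We claim that some edge outside $L$ joins two vertices of $L$. Suppose not. Then the third neighbours $x$ of $a_t$ and $y$ of $b_t$ lie outside $L$. A 4-cycle through $xa_t$ continues from $a_t$ to $b_t$ or to $a_{t-1}$. Its fourth vertex is adjacent to $x$, so it cannot have degree three in $L$.

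- In the first case, the fourth vertex is $y$. Then $xy$ is a further rung.
- In the second case, $t=3$ and the fourth vertex is $a_1$. At most three edges leave the seven vertices $V(L)+x$. By primality there is exactly one other vertex. It is $y$, and it is adjacent to $x$. Again $xy$ is a further rung.

Both cases contradict the choice of $L$, which proves the claim.

It follows that at most two edges leave $V(L)$, so $V(L)=V$. The two edges outside $L$ match $\{a_t,b_t\}$ to $\{a_1,b_1\}$. Let $e$ be the one at $a_t$, and let $b_tp$ be the other. Then $G\ominus e$ consists of:

- the ladder on rungs $2,\dots,t-1$;
- the vertex $p$, joined to $a_2$ and $b_2$;
- the vertex $b_t$, joined to $a_{t-1}$ and $b_{t-1}$;
- the edge $pb_t$.

For $t=3$ this graph is $K_4$. For $t>3$, contracting the triangle $pa_2b_2$ gives the same graph with $t-1$ in place of $t$. So $G\ominus e$ arises from $K_4$ by repeatedly replacing a vertex by a triangle.

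This operation preserves the existence of a Hamilton triple. The three cycles use the three different pairs of edges at the replaced vertex, and we extend each one through all three vertices of the triangle. ∎

## 5. The induction

**Proposition 9.** Let $G=(V,E)\in\mathcal G$.

**(A)** There is a good distribution on $G$ in which every edge is free.

**(B)** Suppose $G$ is prime. Let $e=wu$ be an edge, and put $W=\delta(w)-e$. There is a good distribution on $G$ whose only forced edge is $e$, such that every $F$ with $W\subsetneq F\subseteq E-e$ satisfies the following.

- **(B1)** $\sigma(F)\ge8$, unless $G=K_4$ and $F=E-e$, in which case $\sigma(F)=7$.
- **(B2)** $\sigma(F)\ge9$ if $e$ lies on no 4-cycle and $\delta(u)-e\subseteq F$.

*Proof.* We use induction on $|V|$. At each size we prove (B) before (A).

### Step 1: the graph $K_4$

Part (A) follows from Lemma 4.

For (B), let $a,b$ be the other two vertices. Choose uniformly among the four cycles through $e$, which are two triangles and two Hamilton cycles. Every edge other than $e$ is free. For $F\subseteq E-e$, equation (1) gives

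$$\sigma(F)=3|F|-4[\delta(a)\subseteq F]-4[\delta(b)\subseteq F].$$

If $F$ contains neither star, then $\sigma(F)=3|F|$. If it contains exactly one, then $\sigma(F)\ge5$. If in addition $W\subseteq F$, then $|F|\ge4$ and $\sigma(F)\ge8$. If $F$ contains both stars, then $F=E-e$ and $\sigma(F)=7$.

This proves goodness and (B1). Condition (B2) is vacuous.

### Step 2: part (B) for a prime graph $G\ne K_4$

Let $f_1=uv_1$ and $f_2=uv_2$ be the other two edges at $u$. We will delete one of them at random and force the other.

**Construction.** Let $\{i,j\}=\{1,2\}$, and put $G^i=G\ominus f_i$. In $G^i$, the path $e,f_j$ has become a single edge $e_i=wv_j$. By Lemma 6, the other new edge $h_{v_i}$ meets neither $w$ nor $v_j$. So the edges of $W$ and of $\delta(v_j)-f_j$ are unchanged in $G^i$.

Define a prime graph $H$ and a distribution $\mu^i$ on $G^i$ as follows.

- If $G^i$ is prime, put $H=G^i$. Let $\mu^i$ be given by (B) for the edge $e_i$ and its end $w$.
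- Otherwise, let $Y$ be inclusion-maximal among the sides of proper 3-cuts of $G^i$ that contain both ends of $h_{v_i}$. By Lemma 6, $Y$ exists and avoids $w$ and $v_j$. The graph $H=G^i/Y$ is prime, since a proper 3-cut of $H$ would give a larger choice of $Y$. Take the distribution (B) on $H$ for $e_i$ and $w$, and the distribution (A) on $G^i/(V(G^i)\setminus Y)$. Let $\mu^i$ be their gluing.

By induction and Lemma 5, $\mu^i$ is good, and its only forced edge is $e_i$. Write $\sigma^i$ for its surplus.

**Claim.** Let $W\subsetneq X\subseteq E(G^i)-e_i$. Then $\sigma^i(X)\ge7$. Moreover, $\sigma^i(X)\ge8$ unless both of the following hold: $e$ lies on a 4-cycle of $G$, and $\delta(v_j)-f_j\subseteq X$.

*Proof of the claim.* First consider the exception in (B1) for $H$, namely $H=K_4$ and $E(H)-e_i\subseteq X$. In that case $\delta(v_j)-f_j\subseteq X$. Also, $H$ has an uncontracted vertex $z\notin\{w,v_j\}$, and $wuv_jz$ is a 4-cycle of $G$. So the exception in (B1) implies the exception in the claim. This settles the case $H=G^i$.

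Otherwise use the notation of Lemma 5, with $G_1=H$, $D=\delta(Y)$ and $X_k=X\cap E(G_k)$. Note that $W\subseteq X_1$. There are three cases.

1. Suppose $X_1\ne W$. Then (2) gives $\sigma^i(X)\ge\sigma_1(X_1)$, and we apply (B1) in $H$.
2. Suppose $X_1=W$ and $|X_2|\ge2$. Then (3) and (B1) give $\sigma^i(X)\ge\sigma_1(W\cup D)\ge8$. The exception in (B1) cannot occur, because $|W\cup D|=4$ when $H=K_4$.
3. Suppose $X_1=W$ and $|X_2|\le1$. Then $|X|=3$. The set $X$ is not a cut, since otherwise $X\mathbin\triangle\delta_{G^i}(w)$ would be a cut with two edges. Lemma 3(b) gives $\sigma^i(X)=9$.

This proves the claim.

Now choose $i\in\{1,2\}$ uniformly, sample from $\mu^i$, and lift the result to $G$. The edge $e$ is forced. Each of $f_1,f_2$ is present in exactly one of the two branches, so both are free. Every other edge is free in both branches.

**The surplus.** Fix $F\subseteq E-e$. Let $F^i$ be the projection of $F-f_j$ to $G^i$. It does not contain $e_i$. Put

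$$\varphi_i=[\delta(v_i)-f_i\subseteq F].$$

In branch $i$, the edge $f_j$ is always present. So the surplus of $F$ in that branch equals the surplus of $F-f_j$ minus $5[f_j\in F]$. Apply Lemma 7 to $F-f_j$. The end $u$ of $f_i$ is not full, so $q=\varphi_i$. Summing over both branches and collecting the terms that belong to each $f_i$ gives

$$2\sigma(F)\ge\sigma^1(F^1)+\sigma^2(F^2)+g_1+g_2,\qquad
g_i=\begin{cases}6-5\varphi_i&\text{if }f_i\in F,\\ 3\varphi_i&\text{if }f_i\notin F.\end{cases}\tag{4}$$

In all cases $g_i\ge\varphi_i\ge0$. If $f_i\in F$, then $g_i\ge1$.

**Goodness.** Let $|F|\ge2$. If $|F^1|,|F^2|\ge2$, then (4) gives $\sigma(F)\ge5$.

Suppose instead that $|F^i|\le1$ for some $i$. Then $G^i-F^i-e_i$ is connected. Hence all vertices other than $u$ and $v_i$ lie in one component of $G-F$. So does $u$, because $e\notin F$. Thus $F$ contains no cut except possibly $\delta(v_i)$, and Lemma 3(b) gives $\sigma(F)\ge5$.

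**Conditions (B1) and (B2).** Let $W\subsetneq F$.

Suppose first that $F\subseteq W\cup\{f_1,f_2\}$. Since $e\in C$, the set $C$ contains exactly one edge of $W$ and exactly one of $f_1,f_2$. So $|F\setminus C|\le2$, and (1) gives $\sigma(F)=3|F|\ge9$.

Otherwise $W\subsetneq F^i$ for both $i$. The claim gives $\sigma^i(F^i)\ge8-\varphi_j$. By (4),

$$2\sigma(F)\ge16-\varphi_1-\varphi_2+g_1+g_2\ge16,$$

which is (B1). Under the hypotheses of (B2), the claim gives $\sigma^i(F^i)\ge8$, and we have $g_1,g_2\ge1$. So $2\sigma(F)\ge18$, which is (B2).

### Step 3: part (A) for $G\ne K_4$

If $G$ is not prime, choose a proper 3-cut and glue the distributions (A) of its two contractions. Lemma 5 finishes this case.

Let $G$ be prime, and choose $e=wu$ by Lemma 8. Define a distribution on $G\ominus e$, with surplus $\sigma'$, as follows. If $e$ lies on no 4-cycle, use (A) inductively. Otherwise use the distribution of Lemma 4.

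We now shift the marginal of $e$ from $\frac12$ to $0$ or $1$:

- With probability $\frac12$, use the lift of the distribution on $G\ominus e$.
- With probability $\frac12$, use the distribution (B) on $G$ for $e$ and $w$. Call its surplus $\sigma_B$.

Every edge is free in this mixture.

Let $|F|\ge2$, and let $F'$ be the projection of $F$ to $G\ominus e$. If $|F'|\le1$, then $|F|\le3$ and Lemma 3(c) applies. So assume $|F'|\ge2$, which implies $|F-e|\ge2$.

Let $q$ be the number of full ends of $e$. Since $\sigma_B(F)=\sigma_B(F-e)-5[e\in F]$, Lemma 7 gives

$$2\sigma(F)\ge\sigma'(F')+\sigma_B(F-e)+\gamma,\tag{5}$$

where $\gamma$ takes the following values.

| | $q=0$ | $q=1$ | $q=2$ |
|---|---|---|---|
| $e\in F$ | $6$ | $1$ | $-4$ |
| $e\notin F$ | $0$ | $3$ | $-2$ |

If $q\le1$, then goodness of the two distributions makes the right side of (5) at least 10.

Suppose $q=2$, so that $F$ contains all four edges adjacent to $e$.

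- If $e$ lies on no 4-cycle, then (B2) shows that the right side is at least $5+9-4=10$.
- Otherwise $\sigma'$ comes from Lemma 4. The set $F'$ contains both $h_u$ and $h_w$. By Lemma 6, no proper 3-cut contains either edge, and no vertex meets both. So $F'$ is not a 3-cut, and $\sigma'(F')\ge6$. By (B1), the right side is at least $6+8-4=10$.

Thus $\sigma(F)\ge5$ in every case. This completes the induction. ∎

## 6. Proof of Theorem 1

### Reduction to cubic graphs

Let $G$ be 3-edge-connected with at least two vertices. For each vertex $v$, take a graph $Q_v\in\mathcal G$ with at least $\deg(v)$ edges and size $O(\deg v)$, such as a prism. Subdivide $\deg(v)$ distinct edges of $Q_v$, and attach one edge of $\delta(v)$ to each subdivision vertex. The resulting graph $\widehat G$ is cubic. Call its non-subdivision vertices *branch vertices*.

To see that $\widehat G$ is 3-edge-connected, consider any cut.

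- If it separates two branch vertices of the same $Q_v$, it has at least three edges.
- If all branch vertices lie on one side, then the other side consists of subdivision vertices. One such vertex gives three cut edges, and two or more give at least four.
- In the remaining case, move each subdivision vertex to the side containing the branch vertices of its $Q_v$. This does not increase the size of the cut, and the result is a cut of $G$.

Contracting the gadgets turns a tour of $\widehat G$ into a tour of $G$ with the same multiplicities on $E$. We give the gadget edges weight zero. It therefore suffices to treat $G\in\mathcal G$.

### From even sets to tours

Let $C$ have the distribution of Proposition 9(A). Single edges have surplus 3, so

$$\mathbb E\,r_G(F\setminus C)\ge\frac{5|F|+3}{16}\qquad\text{for every nonempty }F\subseteq E.\tag{6}$$

For a removable set $R\subseteq E\setminus C$, let $T(C,R)$ use each edge of $C$ once, no edge of $R$, and every other edge twice. Its degrees are even, and its support is the connected graph $G-R$. So $T(C,R)$ is a tour.

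Given weights $c\ge0$, choose $R$ by the matroid greedy algorithm in order of decreasing weight. Put $F_t=\{f:c(f)>t\}$ and $c_{\max}=\max_f c(f)$. Then $|R\cap F_t|=r_G(F_t\setminus C)$ for all $t\ge0$. By (6),

$$\mathbb E\,c(R)=\int_0^{c_{\max}}\mathbb E\,r_G(F_t\setminus C)\,dt\ \ge\ \frac5{16}c(E)+\frac3{16}c_{\max}.\tag{7}$$

Therefore

$$\mathbb E\,c(T(C,R))=2c(E)-\mathbb E\,c(C)-2\,\mathbb E\,c(R)\ \le\ \frac78c(E)-\frac38c_{\max}.\tag{8}$$

### Part 1

Keep the law of $C$ fixed. Consider all randomized rules for choosing a removable set $R\subseteq E\setminus C$ given $C$. The resulting vectors $(\Pr[f\in R])_{f\in E}$ form a polytope $P$.

Suppose $\frac5{16}\mathbf 1\notin P$. Then some $c\in\mathbb R^E$ satisfies

$$\max_{y\in P}c\cdot y<\tfrac5{16}c(E).$$

Replace the negative entries of $c$ by zero. The left side does not change, because subsets of removable sets are removable. The right side does not decrease. This contradicts (7).

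So some rule puts every edge in $R$ with probability exactly $\frac5{16}$. Every edge lies in $C$ with probability $\frac12$. Hence $T(C,R)$ doubles each edge with probability $\frac3{16}$, and its expected multiplicity is $\frac12+\frac38=\frac78$.

### Part 2

We first show that $C$ can be sampled in expected polynomial time. Measure the size of a graph by $s=|V|-2$. Proper 3-cuts can be enumerated in polynomial time, and the proof of Lemma 8 is constructive.

Count Step 3, together with the use of Step 2 on the same graph, as one call. After polynomial work, a call does one of three things. It stops, or it recurses on one smaller graph, or it glues two distributions of sizes $s_1\ge s_2\ge2$ with $s_1+s_2\le s$.

To sample a gluing, sample the larger side once. Then sample the smaller side repeatedly until the two samples agree on the cut. By Lemma 3(a), each attempt succeeds with probability $\frac14$. Since

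$$1+s_1^3+4s_2^3\le(s_1+s_2)^3,$$

induction shows that the expected number of calls is at most $s^3$.

If $c=0$, any tour will do. Otherwise, (8) and Markov's inequality show that the greedy tour has weight at most $\frac78c(E)$ with probability at least

$$\frac{3c_{\max}}{7c(E)}\ge\frac3{7|E|}.$$

Repeating until this happens takes expected polynomial time. ∎

## 7. What remains open

We do not claim that $7/8$ is optimal. Lukoťka and Mazák [LM] construct 3-edge-connected cubic graphs on $n$ vertices whose shortest tours have length $(\frac98-o(1))n$. So the best constant in the uniform cover problem lies between $3/4$ and $7/8$. The four-thirds conjecture for $k$-regular $k$-edge-connected graphs with $k\ge4$ is not addressed here.

## References

- **[BL]** S. Boyd and P. Legault. Toward a 6/5 bound for the minimum cost 2-edge connected spanning subgraph. *SIAM J. Discrete Math.*, 2017.
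- **[BS]** S. Boyd and A. Sebő. The salesman's improved tours for fundamental classes. arXiv:1705.02385.
- **[BSSS]** S. Boyd, R. Sitters, S. van der Ster and L. Stougie. The traveling salesman problem on cubic and subcubic graphs. arXiv:1107.1052.
- **[CNP]** G. Cornuéjols, D. Naddef and W. Pulleyblank. The traveling salesman problem in graphs with 3-edge cutsets. *J. ACM*, 1985.
- **[GLL+]** A. Gupta, E. Lee, J. Li, M. Mucha, H. Newman and S. Sarkar. Matroid-based TSP rounding for half-integral solutions. arXiv:2111.09290.
- **[HN]** A. Haddadan and A. Newman. Towards improving Christofides algorithm on fundamental classes by gluing convex combinations of tours. arXiv:1907.02120.
- **[HNR]** A. Haddadan, A. Newman and R. Ravi. Shorter tours and longer detours: uniform covers and a bit beyond. arXiv:1707.05387.
- **[KKO]** A. Karlin, N. Klein and S. Oveis Gharan. A (slightly) improved bound on the integrality gap of the subtour LP for TSP. *FOCS*, 2022.
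- **[LM]** R. Lukoťka and J. Mazák. Simple cubic graphs with no short traveling salesman tour. arXiv:1712.10167.
- **[MS]** T. Mömke and O. Svensson. Removing and adding edges for the traveling salesman problem. *J. ACM*, 2016.
- **[SBS]** A. Sebő, Y. Benchetrit and M. Stehlík. Problems about uniform covers, with tours and detours. *Oberwolfach Report* 51/2014.
- **[W]** L. A. Wolsey. Heuristic analysis, linear programming and branch and bound. *Math. Programming Study* 13 (1980), 121–134.
- **[WYY]** M. C. Wigal, Y. Yoo and X. Yu. Approximating TSP walks in subcubic graphs. arXiv:2112.06278.
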